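\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sol}{\mathcal S}
\newcommand{\z}{\mathfrak z}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\sc Proof.}\ }
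\newcommand{\rem}{\noindent{\sc Remark.}\ }
\newcommand{\halmos}{\hfill$\Diamond$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Chiral WZW Models of Disconnected Lie Groups]
{Chiral Wess--Zumino--Witten Models of Disconnected Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every compact Lie group $K$, connected or not, and every positive
class in $H^{4}(BK,\IZ)$ we attach a unitary modular category and a
completely rational conformal net whose sectors form that category.
We also show that an indefinite level can give a modular category
which is realised by no lattice orbifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a compact Lie group, $K_{0}$ its identity component and
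$\Pi=K/K_{0}$. A level for $K$ is a class
\begin{equation}
k\in H^{4}(BK,\IZ)
\end{equation}
It determines an invariant symmetric form on the Lie algebra of $K$,
and is called positive if that form is positive definite. Levels label
the Chern--Simons theories with gauge group $K$. It has been expected
since \cite{MS,DW} that a positive level gives rise to a modular tensor
category $\C(K,k)$, and that this is the representation category of a
chiral conformal field theory. We understand the latter to be a
completely rational conformal net $\A$, so that one asks for
\begin{equation}\label{eq:goal}
\Rep\A\cong\C(K,k)
\end{equation}

Two extreme cases are known. If $K$ is connected, the objects of
$\C(K,k)$ are positive energy representations of the loop group $LK$.
For simple groups, these were classified in \cite{PS} when $K$ is simply
connected and in \cite{TL} when it is not. The net is a simple current
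extension of a loop group net \cite{He}, whose complete rationality is
the outcome of work beginning with \cite{Wa}, see \cite{DX,Te}. If $K$ is
finite, $\C(K,k)$ is a twisted quantum double, and \eqref{eq:goal} was
solved by Evans and Gannon \cite{EG}. For arbitrary $K$, Freed, Hopkins
and Teleman \cite{FHT} related the representations of the twisted loop
groups to twisted $K$--theory, but to our knowledge neither the category
nor the net has been constructed.

We construct both for every $K$ and every positive $k$. One cannot simply
take the fixed points of $\Pi$ in the net of $K_{0}$. The group $\Pi$ acts
on that net only up to the action of $K_{0}$, which is not trivial, and
$k$ carries information which is lost on restriction to $K_{0}$. Our
starting point is the passage from a simply connected group $G$ to $G/Z$
in \cite{TL}, effected by adjoining loops with a discontinuity in $Z$. We
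write
\begin{equation}
K=(H\rtimes F)/M
\end{equation}
where $H$ covers $K_{0}$, and $F$ and $M$ are finite. The subgroup $M$ is in
general neither central nor contained in $H$, and the corresponding
discontinuous loops define twisted sectors. The level supplies the data
needed to adjoin them to an orbifold by $F$ without violating locality.
The paper is arranged as follows.

Section \ref{se:crossed} collects what we need on orbifolds and crossed
categories, and describes the effect of adjoining a group of invertible
twisted sectors.

In section \ref{se:gauging}, we prove that any gauging of the sectors of
a completely rational net is again the category of sectors of such a net,
provided the underlying symmetries come from automorphisms of the net.
The device of killing a cocycle on a larger group and then extending the
orbifold is that of \cite{EG}, where the initial net is trivial.

In section \ref{se:anomaly}, we let $H\rtimes F$ act, modulo inner
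automorphisms, on the net of $H$ and express the resulting 3--cocycle in
terms of $k$. For tori and simple groups, such anomalous actions are
studied in \cite{BK1,BK2}.

The main result, theorem \ref{th:main}, is in section \ref{se:net}. We
construct the net, show that its category of sectors depends only on
$(K,k)$, and identify it as a gauging of $\C(K_{0},k)$ by $\Pi$.

Section \ref{se:indefinite} concerns the positivity of $k$. For a torus,
every non--degenerate level gives the same category as a positive level
of some other torus. This fails for extensions of $\IZ_{39}$ by a torus,
as a consequence of Artin reciprocity. We obtain an integral modular
category of odd dimension which arises from no extension of an orbifold of
a lattice net.

\medskip
\rem In physical terms, we give a chiral boundary to every Chern--Simons
theory with compact gauge group and positive level. Two questions are left
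open. We do not match the irreducible sectors of our net with the basis of
twisted $K$--theory given in \cite{FHT}. Nor do we decide whether the
category of section \ref{se:indefinite} is realised by a net of some other
kind.

\section{Orbifolds and crossed categories}\label{se:crossed}

\subsection{Extensions of modular categories}\label{ss:ext}

By a modular category we mean a non--degenerate braided fusion category
over $\IC$. Dimensions are Frobenius--Perron dimensions, and an \'etale
algebra is a commutative, separable and connected one. The following facts
are in \cite[\S 3]{DMNO}. The local modules over an \'etale algebra $R$ in a
modular category $\D$ form a modular category $\D_{R}^{0}$ of dimension
$\dim\D/(\dim R)^{2}$, which may be computed in stages along any
subalgebra of $R$. A braided tensor functor defined on a modular category
is fully faithful, and is therefore an equivalence if its source and
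target have the same dimension.

Let $F$ be a finite group. An $F$--extension of a modular category $\C$ is
a braided $F$--crossed fusion category $\X=\bigoplus_{f\in F}\X_{f}$ with
$\X_{1}=\C$ and all $\X_{f}$ non--zero. Thus $F$ acts on $\X$, and there are
coherent isomorphisms
\begin{equation}
c_{X,Y}:X\otimes Y\longrightarrow f(Y)\otimes X,\qquad X\in\X_{f}
\end{equation}
Each $\X_{f}$ has dimension $\dim\C$. The equivariant objects form a modular
category $\X^{F}$ of dimension $|F|^{2}\dim\C$, called a gauging of $\C$ by
$F$. Its braiding is $c$ followed by the structure map $f(Y)\to Y$. It
contains $\Rep F$, and any modular category containing $\Rep F$ arises in
this way from a unique $F$--extension. For a subgroup $F'$, the local
modules over $\Fun(F/F')\in\Rep F$ are the gauging $(\X_{F'})^{F'}$, where
$\X_{F'}=\bigoplus_{f\in F'}\X_{f}$. See \cite[\S 4.4]{DGNO} for these
statements.

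Extensions can be pulled back along homomorphisms, and multiplied by
$\X\times_{F}\Y=\bigoplus_{f}\X_{f}\boxtimes\Y_{f}$. An $F$--extension
determines a homomorphism from $F$ to the group $\Aut\C$ of classes of
braided autoequivalences. Let $\C^{\times}$ be the group of invertible
objects of $\C$. By \cite{ENO}, a given homomorphism comes from an extension
when two obstructions, in $H^{3}(F,\C^{\times})$ and $H^{4}(F,\IC^{*})$,
vanish. Two extensions with the same homomorphism differ by a class in
$H^{2}(F,\C^{\times})$ and, if this is zero, by one in $H^{3}(F,\IC^{*})$. These
differences are natural under pull--back. In particular, the extensions of
$\Vect$ are the categories $\Vect_{F}^{\omega}$, $\omega\in H^{3}(F,\T)$.

\subsection{Solitons}\label{ss:solitons}

Nets are irreducible, local and diffeomorphism covariant, and rational will
mean completely rational. The representations of finite index of a rational
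net $\A$ form a unitary modular category $\Rep\A$ \cite{KLM}, and $\A$ is
holomorphic if $\Rep\A=\Vect$. Any \'etale algebra $R$ in $\Rep\A$ is a
Q--system \cite{CGGH}. It defines a rational extension of $\A$ with category
$(\Rep\A)^{0}_{R}$ \cite{LR,BKL}.

Remove a point from the circle and consider the union of the algebras
$\A(J)$ over bounded intervals $J\subset\IR$. If $f$ is an automorphism of
$\A$, an $f$--soliton localised in $I$ is a transportable endomorphism of this
union which acts trivially to the left of $I$ and as $f$ to its right. We
write $(\sigma,\sigma')$ for the space of intertwiners from $\sigma$ to
$\sigma'$, and set ${}^{f}\sigma=f\sigma f^{-1}$. The tensor product of
$T\in(\sigma,\sigma')$ with another intertwiner $S$ is $T\sigma(S)$.

\begin{theorem}[Xu \cite{Xu}, M\"uger \cite{Mu}]\label{th:muger}
Let a finite group $F$ act faithfully on a rational net $\A$. The solitons
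of finite index form an $F$--extension $\Sol_{F}(\A)$ of $\Rep\A$, in which
$c_{\rho,\sigma}=1$ whenever $\rho$ is localised to the left of $\sigma$. The
net $\A^{F}$ is rational, and $\Rep\A^{F}\cong\Sol_{F}(\A)^{F}$.
\end{theorem}

Conversely, if $\Rep F\subset\Rep\A'$, the extension of $\A'$ by $\Fun(F)$
carries a faithful action of $F$ with fixed points $\A'$. For actions which
are not faithful, we define $\Sol_{F}(\A)$ by pull--back. Then
\begin{equation}\label{eq:product}
\Sol_{F}(\A\otimes\A')\cong\Sol_{F}(\A)\times_{F}\Sol_{F}(\A')
\end{equation}
since the tensor product of solitons is a fully faithful functor between
categories of equal dimension.

\subsection{Flux algebras}

Let $\X$ be an $F$--extension of $\C$. Consider a finite group $M$ with an
action $m\mapsto{}^{f}m$ of $F$, and an equivariant homomorphism
$\partial:M\to F$. Suppose given invertible objects $a_{m}\in\X_{\partial m}$,
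with $a_{m}\cong 1$ only for $m=1$, and isomorphisms
\begin{equation}
\mu_{m,m'}:a_{m}\otimes a_{m'}\longrightarrow a_{mm'},\qquad
e_{f,m}:f(a_{m})\longrightarrow a_{{}^{f}m}
\end{equation}
which make $R=\bigoplus_{m}a_{m}$ a commutative algebra in $\X^{F}$. We call
$R$ a flux algebra. It is \'etale of dimension $|M|$, since it contains the
unit once and $|M|^{-1}\sum\mu_{m,m'}^{-1}$ splits its multiplication. Set
$N=\partial M$ and $R_{1}=\bigoplus_{m\in\Ker\partial}a_{m}$.

\begin{lemma}\label{le:flux}\hfill
\begin{enumerate}
\item Let $F'\subseteq F$ satisfy $F'N=F$, and let $R'$ be the part of $R$
with degrees in $F'$. Then $(\X^{F})^{0}_{R}\cong((\X_{F'})^{F'})^{0}_{R'}$.
\item $(\X^{F})^{0}_{R}$ is a gauging of $\C^{0}_{R_{1}}$ by $F/N$. The action
of $F/N$ is induced by that of $F$ on $\C$ and $R_{1}$.
\end{enumerate}
\end{lemma}
\pf
(1) For a local $R$--module $X$, let $X'$ be its part with degrees in $F'$.
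This is an $F'$--equivariant local $R'$--module. Since the $a_{m}$ are
invertible and $F=F'N$, multiplication gives $X'\otimes_{R'}R\cong X$. It
follows that $X'\otimes_{R'}Y'\to(X\otimes_{R}Y)'$ is an isomorphism. The
braiding of $X$ and $Y$ restricts to that of $X'$ and $Y'$, so $X\mapsto X'$
is a braided tensor functor. Its source and target both have dimension
$|F/N|^{2}\dim\C/|\Ker\partial|^{2}$, and it is therefore an equivalence.

(2) The monodromy of $V\in\Rep F$ with an object of degree $f$ is the action
of $f$ on $V$. Thus $\Rep(F/N)$ centralises $R$, and the free modules
$V\otimes R$, $V\in\Rep(F/N)$, are local. They form a copy of $\Rep(F/N)$
because $R$ contains the unit once. Hence $(\X^{F})^{0}_{R}$ is a gauging by
$F/N$ of the category of local modules over $\Fun(F/N)\otimes R$. Computing
the latter in the opposite order gives $((\X_{N})^{N})^{0}_{R}$, with its
natural action of $F/N$. By (1), applied to the trivial subgroup of $N$, the
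part of degree one identifies this with $\C^{0}_{R_{1}}$, compatibly with
the action of $F$.
\halmos

\section{Gauging the symmetries of a net}\label{se:gauging}

\begin{lemma}\label{le:inflate}
Let $F$ be a finite group and $W$ a finite $F$--module, or $\IC^{*}$ with the
trivial action. Any class in $H^{n}(F,W)$, $n\geq 2$, pulls back to zero under
some surjection of finite groups $\wh F\to F$.
\end{lemma}
\pf
A class with coefficients in $\IC^{*}$ comes from the $|F|$th roots of unity,
so we may assume $W$ finite. For $n=2$, take for $\wh F$ the extension of $F$
by $W$ which the class defines. For $n>2$, embed $W$ in the coinduced module,
with finite quotient $W'$. The connecting map $H^{n-1}(F,W')\to H^{n}(F,W)$ is
onto and commutes with pull--back, and the result follows by induction.
\halmos

\begin{theorem}\label{th:gauging}
Let $\A$ be a rational net, $\Gamma$ a finite group of automorphisms of $\A$
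and $\X$ an $F$--extension of $\C=\Rep\A$. Assume that the image of $F$ in
$\Aut\C$ is contained in that of $\Gamma$. Then there is a rational net $\B$
with a faithful action of $F$ such that
\begin{equation}
\Sol_{F}(\B)\cong\X\qquad\text{and}\qquad\Rep\B^{F}\cong\X^{F}
\end{equation}
\end{theorem}
\pf
The fibre product $F_{1}$ of $F$ and $\Gamma$ over $\Aut\C$ maps onto $F$ and
acts on $\A$. The extension $\Sol_{F_{1}}(\A)$ and the pull--back of $\X$ define
the same homomorphism $F_{1}\to\Aut\C$. Applying lemma \ref{le:inflate} to
their difference in degree two and then in degree three, we find a finite
group $\wh F$ acting on $\A$ and a surjection $p:\wh F\to F$ with
$\Sol_{\wh F}(\A)\cong p^{*}\X$.

The group $\wh F$ acts faithfully, by permutations, on a tensor power of the
level one $E_{8}$ net. Let $\E$ be the $|\wh F|$th tensor power of this
holomorphic net, with the diagonal action. Since $|\wh F|$ annihilates
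$H^{3}(\wh F,\T)$, the extension $\Sol_{\wh F}(\E)$ is trivial by
\eqref{eq:product}. Therefore
\begin{equation}
\Rep(\A\otimes\E)^{\wh F}\cong(p^{*}\X)^{\wh F}
\end{equation}

Denote by $X\delta_{x}$ the copy of $X\in\X_{p(x)}$ in degree $x\in\wh F$, and
let $N=\Ker p$. The group algebra $R=\bigoplus_{n\in N}\delta_{n}$, on which
$\wh F$ acts by conjugation, is a flux algebra. For $X\in\X^{F}$, the object
$\wh X=\bigoplus_{x}X_{p(x)}\delta_{x}$ is an equivariant $R$--module under
$\delta_{x}\delta_{n}=\delta_{xn}$. Because $N$ acts trivially on $X$, the
monodromy sends $\delta_{x}\otimes\delta_{n}$ to
$\delta_{mxm^{-1}}\otimes\delta_{m}$ with $m=xnx^{-1}$. Both have product
$\delta_{xn}$, so $\wh X$ is local. The functor $X\mapsto\wh X$ is braided and
monoidal, and its source and target have dimension $|F|^{2}\dim\C$. The
extension of $(\A\otimes\E)^{\wh F}$ by $R$ therefore has category $\X^{F}$.
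We take for $\B$ its further extension by $\Fun(F)$.
\halmos

Taking $\A$ trivial, we recover the following.

\begin{corollary}[Evans--Gannon \cite{EG}]\label{co:EG}
For any finite group $F$ and $\omega\in H^{3}(F,\T)$, there is a holomorphic
net $\E$ with a faithful action of $F$ such that
$\Sol_{F}(\E)\cong\Vect_{F}^{\omega}$.
\end{corollary}

\section{The anomaly of a compact group}\label{se:anomaly}

\subsection{Levels}

For a compact Lie group, cohomology defined by Borel cochains coincides with
that of the classifying space when the coefficients are discrete, and
vanishes in positive degrees when they are real \cite{Wi}. Hence
\begin{equation}\label{eq:wigner}
H^{3}_{\mathrm{Borel}}(K,\T)\cong H^{4}(BK,\IZ)
\end{equation}
The sign of this isomorphism is a convention, which we fix in proposition
\ref{pr:connected}. From now on $k$ is a positive level, and $\omega$ is a
normalised Borel cocycle representing it. The form $\ip{\cdot}{\cdot}$
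attached to $k$ is normalised as follows. On a torus $\mathfrak t/L$ mapping
to $K$, the class $k$ pulls back to $\frac12\ip{c}{c}$, where $c$ is the
tautological class of degree two with coefficients in $L$. In particular,
$L$ is an even lattice.

Let $G$ be the universal cover of $[K_{0},K_{0}]$, and write the connected
centre of $K_{0}$ as $\z/\Lambda$. For a positive multiple $n$ of $2|\Pi|$, set
\begin{equation}
H=H_{n}=G\times\z/n\Lambda
\end{equation}
The natural map $\pi:H\to K_{0}$ is a finite covering, and conjugation by $K$
lifts to $H$. Let $U$ be the vacuum representation of $LH$ at level
$\pi^{*}k$, and $\A_{n}$ the net it generates. This is a tensor product of
loop group nets of simple groups with the net of the lattice $n\Lambda$, and
is rational \cite{Te,DX}. If $n$ divides $n'$, then $\A_{n'}$ is a subnet of
$\A_{n}$.

\begin{lemma}\label{le:action}
$K$ acts on $\A_{n}$ in such a way that $gU(\gamma)g^{-1}$ is proportional to
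$U(g\gamma g^{-1})$ for $g\in K$ and $\gamma\in LH$, and that $\pi(h)$ acts as
$\Ad U(h)$ for $h\in H$.
\end{lemma}
\pf
Automorphisms of $G$ preserving the level act on its vacuum representation.
Since all inner products in $n\Lambda$ are even, the lattice net involves no
sign cocycle, and $\Hom(n\Lambda,\T)\rtimes O(\Lambda)$ acts on it. A constant
loop $\xi\in\z$ acts by the character $e^{2\pi i\ip{\xi}{\cdot}}$. We must
therefore extend this map to a crossed homomorphism
$\chi:K\to\Hom(n\Lambda,\T)$.

The group $K/[K_{0},K_{0}]$ is an extension of $\Pi$ by a torus
$S=\z/\Lambda_{S}$, with $\ip{\Lambda_{S}}{\Lambda}\subseteq\IZ$. Choose
representatives $r_{a}$, $a\in\Pi$. The transfer
$\tau(g)=\sum_{a}gr_{a}r_{ga}^{-1}$ is a crossed homomorphism to $S$ which
restricts to multiplication by $|\Pi|$ on $S$. It suffices to put
$\chi(g)=e^{2\pi i\ip{\tau(g)}{\cdot}/|\Pi|}$.
\halmos

Two choices of $\chi$ differ by a class in $H^{1}(\Pi,\Hom(n\Lambda,\T))$.
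Restriction to $n|\Pi|\Lambda$ multiplies this class by $|\Pi|$. The two
actions therefore become conjugate, by a central constant loop, on
$\A_{n|\Pi|}$.

\subsection{Discontinuous loops}\label{ss:kinks}

Let $T$ be a maximal torus of $K_{0}$, and $K_{1}\subseteq K$ the normaliser of
$T$ and of a Weyl chamber. This is an extension of $\Pi$ by $T$. Call a finite
subgroup $F\subset K_{1}$ admissible if it maps onto $\Pi$. Such subgroups
exist because $H^{2}(\Pi,T)$ is annihilated by $|\Pi|$, so that the extension
class comes from the $|\Pi|$--torsion of $T$. Fix one, and set
\begin{equation}
\wt K=H\rtimes F,\qquad\pi(h,f)=\pi(h)f,\qquad\partial(h,f)=f
\end{equation}
Thus $\pi:\wt K\to K$ is onto, with finite kernel $M$.

Fix a bounded interval $I\subset\IR$. A smooth path $p:\IR\to H$ which is
constant on either side of $I$ defines an automorphism $\alpha_{p}$. On
$\A_{n}(J)$, it is $\Ad U(\gamma)$ for any loop $\gamma$ which agrees with $p$
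near the closure of $J$. By locality, this does not depend on $\gamma$. We have
$\alpha_{p}\alpha_{q}=\alpha_{pq}$ and $g\alpha_{p}g^{-1}=\alpha_{gpg^{-1}}$. If
$p=1$ outside $I$, then $\alpha_{p}=\Ad U(p)$ with $U(p)\in\A_{n}(I)$.

Choose paths $p_{h}$, Borel in $h\in H$, equal to $h$ to the left of $I$ and
to $1$ to its right, with $p_{1}=1$. For $x=(h,f)\in\wt K$, put
$\alpha^{0}_{x}=\alpha_{p_{h}}f$. This acts as $\pi(x)$ to the left of $I$ and as
$\partial x$ to its right. If $y=(h',f')$, then
\begin{equation}
\alpha^{0}_{x}\alpha^{0}_{y}=\Ad v^{0}(x,y)\,\alpha^{0}_{xy},\qquad
v^{0}(x,y)=U\bigl(p_{h}\cdot fp_{h'}f^{-1}\cdot p_{h\,fh'f^{-1}}^{-1}\bigr)
\end{equation}
We choose the phases so that $v^{0}$ is Borel, normalised and equal to $1$ on
$F\times F$. Since $\A_{n}(I)$ is a factor,
\begin{equation}\label{eq:cocycle}
\alpha^{0}_{x}(v^{0}(y,z))\,v^{0}(x,yz)=\omega^{0}(x,y,z)\,v^{0}(x,y)\,v^{0}(xy,z)
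\end{equation}
for a Borel 3--cocycle $\omega^{0}$ on $\wt K$. Its class
$o_{n}\in H^{4}(B\wt K,\IZ)$ is independent of the paths and phases, and
vanishes on $F$.

\subsection{Computation of the anomaly}

\begin{proposition}\label{pr:connected}
The restriction of $o_{n}$ to $H$ is $\pi^{*}k$.
\end{proposition}
\pf
The group $H^{4}(BH,\IZ)$ embeds in the torsion--free group
$H^{4}(B(\mathfrak t/L),\IZ)$, where $\mathfrak t/L$ is a maximal torus of $H$.
We may therefore compute on this torus. Let $\phi$ be a smooth real function
equal to $1$ to the left of $I$ and to $0$ to its right. The paths $\phi\xi$,
$\xi\in\mathfrak t$, give an action $\alpha_{\xi}$ of $\mathfrak t$. For
$\lambda\in L$, it is implemented by $W_{\lambda}=U(\phi\lambda)$. Since
$\int\phi\phi'=-\frac12$, the commutation relations of the loop group
\cite[\S 4.8]{PS} read
\begin{equation}
\alpha_{\xi}(W_{\lambda})=e^{\epsilon\pi i\ip{\xi}{\lambda}}W_{\lambda}
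\end{equation}
where the sign $\epsilon$ depends only on conventions. In particular the
$W_{\lambda}$ commute up to sign, and their phases may be chosen so that
$W_{\lambda}W_{\lambda'}=\pm W_{\lambda+\lambda'}$.

Let $s$ be a Borel section of $\mathfrak t\to\mathfrak t/L$. Its coboundary
$c(x,y)=s(x)+s(y)-s(x+y)$ represents the tautological class. Using the paths
$\phi s(x)$, we have $v^{0}(x,y)=W_{c(x,y)}$, and \eqref{eq:cocycle} gives
\begin{equation}
\omega^{0}(x,y,z)^{2}=e^{2\pi i\epsilon\ip{s(x)}{c(y,z)}}
\end{equation}
The coboundary of the real cochain $\ip{s}{c}$ is $\ip{c}{c}$. Hence
$2o_{n}=\pm\ip{c}{c}$ on the torus, with a universal sign. We fix the sign in
\eqref{eq:wigner} so that it is positive.
\halmos

\begin{lemma}\label{le:cover}
Let $\delta\in H^{j}(B(H_{n}\rtimes F),\IZ)$, $j=3$ or $4$, restrict to zero on
$H_{n}$ and on $F$. Then $\delta$ pulls back to zero on $H_{n|F|}\rtimes F$.
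\end{lemma}
\pf
Consider the Serre spectral sequence of $BH_{n}\to B(H_{n}\rtimes F)\to BF$. The
fibre has no cohomology in degrees one and three, and
$H^{2}(BH_{n},\IZ)=(n\Lambda)^{*}$. The leading term of $\delta$ thus lies in a
subquotient of $H^{j-2}(F,(n\Lambda)^{*})$. The covering $H_{n|F|}\to H_{n}$
induces multiplication by $|F|$ on these coefficients, and so annihilates that
term. The pull--back of $\delta$ then comes from $BF$. It is zero because it
vanishes on $F$.
\halmos

\begin{proposition}\label{pr:anomaly}
If $n$ is sufficiently divisible, then $o_{n}=\pi^{*}k-\partial^{*}(k|_{F})$.
\end{proposition}
\pf
The difference $\delta_{n}$ of the two sides vanishes on $F$, and on $H_{n}$ by
proposition \ref{pr:connected}. Let $n'$ be a multiple of $n$. Paths in
$H_{n'}$ project to paths in $H_{n}$. The automorphisms defining $o_{n'}$
therefore extend from $\A_{n'}$ to $\A_{n}$, where they differ by inner
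automorphisms from those defining $o_{n}$. It follows that $\delta_{n}$ pulls
back to $\delta_{n'}$, and lemma \ref{le:cover} applies.
\halmos

\section{The net attached to a level}\label{se:net}

\subsection{The algebra of discontinuous loops}\label{ss:algebra}

Let $n$ be as in proposition \ref{pr:anomaly}. By corollary \ref{co:EG}, there
is a holomorphic net $\E$ with a faithful action of $F$, with $f$--solitons
$\beta_{f}$ localised in $I$, and with unitaries $w(f,f')\in\E(I)$ implementing
$\beta_{f}\beta_{f'}\beta_{ff'}^{-1}$, whose cocycle in the sense of
\eqref{eq:cocycle} is $\omega|_{F}$. The $\beta_{f}$ are automorphisms, and we
take $\beta_{1}=1$ and $w$ normalised. Let $F$ act diagonally on
\begin{equation}
\B=\A_{n}\otimes\E
\end{equation}
and put $\alpha_{x}=\alpha^{0}_{x}\otimes\beta_{\partial x}$ for $x\in\wt K$.

By proposition \ref{pr:anomaly}, the cocycle of $v^{0}\otimes w$ is cohomologous
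to $\pi^{*}\omega$. Multiplying by a normalised Borel 2--cochain $b$, we obtain
unitaries $v=b\cdot(v^{0}\otimes w)$ whose cocycle is exactly $\pi^{*}\omega$.
The restriction of $b$ to $F$ is a cocycle. Dividing by its pull--back under
$\partial$, we may assume that $b=1$ on $F\times F$. The intertwiners
$\mu_{x,y}=v(x,y)^{*}\in(\alpha_{x}\alpha_{y},\alpha_{xy})$ satisfy
\begin{equation}\label{eq:assoc}
\mu_{xy,z}(\mu_{x,y}\otimes 1)=
\omega(\pi x,\pi y,\pi z)\,\mu_{x,yz}(1\otimes\mu_{y,z})
\end{equation}
Since $\omega$ is normalised, the scalar is $1$ as soon as one of $x,y,z$ lies
in $M=\Ker\pi$.

The automorphism $\alpha_{x}$ acts as $\pi(x)\otimes 1$ to the left of $I$ and as
$\partial x$ to its right. It is therefore a $\partial x$--soliton of $\B$ if
$x\in M$. For general $x$ it is not a soliton, but it can still be braided
past one.

\begin{lemma}\label{le:braid}
For $x\in\wt K$ and a soliton $\sigma$ localised in $I$, there is a unitary
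$c_{x,\sigma}\in(\alpha_{x}\sigma,{}^{\partial x}\sigma\,\alpha_{x})$ which is the
crossed braiding if $x\in M$. For $T\in(\sigma,\sigma')$, these satisfy
\begin{align}
c_{x,\sigma'}(1\otimes T)&=(\partial x(T)\otimes 1)\,c_{x,\sigma}\label{eq:c1}\\
c_{x,\sigma\sigma'}&=(1\otimes c_{x,\sigma'})(c_{x,\sigma}\otimes 1)\label{eq:c2}\\
c_{xy,\sigma}(\mu_{x,y}\otimes 1)&=
(1\otimes\mu_{x,y})(c_{x,{}^{\partial y}\sigma}\otimes 1)(1\otimes c_{y,\sigma})
\label{eq:c3}
\end{align}
where $\sigma,\sigma'$ have the same degree in \eqref{eq:c1}.
\end{lemma}
\pf
Let $I'$ lie to the left of $I$, at a positive distance from it. Translating
$p_{h}$ and transporting $\beta_{f}$, we find a unitary $u_{x}$ such that
$\alpha'_{x}=\Ad u_{x}\,\alpha_{x}$ acts as $\pi(x)\otimes 1$ to the left of $I'$
and as $\partial x$ to its right. Then
$\alpha'_{x}\sigma={}^{\partial x}\sigma\,\alpha'_{x}$. Indeed, both sides equal
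$\alpha'_{x}$ to the left of $I$ and $\partial x\circ\sigma$ to the right of $I'$.
Put
\begin{equation}
c_{x,\sigma}={}^{\partial x}\sigma(u_{x})^{*}\,u_{x}
\end{equation}
By Haag duality, another choice of $u_{x}$ differs by a unitary localised to
the left of $I$, where solitons act trivially. So $c_{x,\sigma}$ is well
defined, and it is the crossed braiding for $x\in M$ by theorem
\ref{th:muger}.

To check the identities, we may transport them by the $u_{x}$. This replaces
$\alpha_{x}$ by $\alpha'_{x}$ and every $c_{x,\sigma}$ by $1$. Then \eqref{eq:c2} is
trivial, and \eqref{eq:c1} holds because $\alpha'_{x}$ acts as $\partial x$ on
$T\in\B(I)$. Finally \eqref{eq:c3} holds because the transported $\mu_{x,y}$
lies in $\B(I')$.
\halmos

The connected group $H$ centralises the finite normal subgroup $M$.
Conjugation ${}^{x}m=xmx^{-1}$ therefore defines an action of $F$ on $M$, for
which $\partial:M\to F$ is equivariant. The image and kernel of this map are
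\begin{equation}
N=F\cap K_{0},\qquad Z=\Ker(\pi:H\to K_{0})
\end{equation}

\begin{proposition}\label{pr:flux}
$R=\bigoplus_{m\in M}\alpha_{m}$ is a flux algebra in $\Sol_{F}(\B)^{F}$, with
multiplication $\mu$.
\end{proposition}
\pf
Associativity is \eqref{eq:assoc}. For $x\in\wt K$ and $m\in M$, set
\begin{equation}\label{eq:t}
t_{x,m}=\mu_{{}^{x}m,x}^{-1}\,\mu_{x,m}\in(\alpha_{x}\alpha_{m},\alpha_{{}^{x}m}\alpha_{x})
\end{equation}
Applying \eqref{eq:assoc} to the triples $(x,m,m')$, $({}^{x}m,x,m')$,
$({}^{x}m,{}^{x}m',x)$, and then to $(x,y,m)$, $(x,{}^{y}m,y)$, $({}^{xy}m,x,y)$,
each of which has an entry in $M$, we get
\begin{align}
t_{x,mm'}(1\otimes\mu_{m,m'})&=
(\mu_{{}^{x}m,{}^{x}m'}\otimes 1)(1\otimes t_{x,m'})(t_{x,m}\otimes 1)\label{eq:t1}\\
t_{xy,m}(\mu_{x,y}\otimes 1)&=
(1\otimes\mu_{x,y})(t_{x,{}^{y}m}\otimes 1)(1\otimes t_{y,m})\label{eq:t2}
\end{align}
Since $\alpha_{x}$ is an automorphism, there is a unique unitary
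$e_{x,m}\in({}^{\partial x}\alpha_{m},\alpha_{{}^{x}m})$ such that
\begin{equation}\label{eq:e}
t_{x,m}=(e_{x,m}\otimes 1)\,c_{x,\alpha_{m}}
\end{equation}
Substituting this in \eqref{eq:t1}--\eqref{eq:t2} and using lemma
\ref{le:braid} yields
\begin{align}
e_{x,mm'}\,\partial x(\mu_{m,m'})&=\mu_{{}^{x}m,{}^{x}m'}(e_{x,m}\otimes e_{x,m'})
\label{eq:e1}\\
e_{xy,m}&=e_{x,{}^{y}m}\,\partial x(e_{y,m})\label{eq:e2}
\end{align}

For $h\in H$, the intertwiner $e_{h,m}\in(\alpha_{m},\alpha_{m})$ is a scalar. By
\eqref{eq:e1}--\eqref{eq:e2}, it is multiplicative in both $m$ and $h$. Thus
$h\mapsto e_{h,m}$ is a homomorphism to the $|M|$th roots of unity. Every element
of $H$ is an $|M|$th power, so $e_{h,m}=1$. By \eqref{eq:e2}, $e_{x,m}$ then
depends on $x$ only through $\partial x$, and \eqref{eq:e1}--\eqref{eq:e2} say
that $R$ is an $F$--equivariant algebra.

For $x\in M$, the right--hand side of \eqref{eq:e} is the braiding of
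$\alpha_{x}$ and $\alpha_{m}$ in $\Sol_{F}(\B)^{F}$. By \eqref{eq:t}, $\mu$ is
invariant under it, so $R$ is commutative.

It remains to see that $\alpha_{z}$ is not the trivial sector if $1\neq z\in Z$.
If $z$ has a non--trivial component in a simple factor of $G$, of level $\ell$,
then $\alpha_{z}$ takes the vacuum representation of that factor to one whose
highest weight is $\ell$ times a fundamental coweight \cite[\S 4]{TL}. If its
component in $\z/n\Lambda$ is non--trivial, $\alpha_{z}$ shifts the charge by a
vector which is not in $n\Lambda$.
\halmos

\subsection{The main theorem}

Let $\A_{K,k}$ be the extension of $\B^{F}$ defined by $R$.

\begin{theorem}\label{th:main}
Let $K$ be a compact Lie group and $k\in H^{4}(BK,\IZ)$ a positive level. Then
$\A_{K,k}$ is a completely rational conformal net. Up to braided equivalence,
the unitary modular category
\begin{equation}
\C(K,k)=\Rep\A_{K,k}
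\end{equation}
depends only on $K$ and $k$. It has the following properties.
\begin{enumerate}
\item If $K$ is connected, $\C(K,k)$ is the category of the simple current
extension of the loop group net of $H$ by $\Ker(H\to K)$. If $K$ is finite,
it is the Drinfeld centre of $\Vect_{K}^{\omega}$.
\item $\A_{K,k}=\B_{0}^{\Pi}$ for a faithful action of $\Pi$ on a rational net
$\B_{0}$ with $\Rep\B_{0}\cong\C(K_{0},k)$. The action of $\Pi$ on this
category is induced by conjugation in $K$.
\item If $K'\subseteq K$ is an open subgroup, then
$\C(K',k)\cong\Rep\B_{0}^{K'/K_{0}}$.
\item Adding to $k$ the pull--back of $a\in H^{4}(B\Pi,\IZ)$ replaces the
extension $\Sol_{\Pi}(\B_{0})$ by $\Sol_{\Pi}(\B_{0})\times_{\Pi}\Vect_{\Pi}^{a}$.
\end{enumerate}
Moreover, every gauging of $\C(K_{0},k)$ by $\Pi$ with the same underlying
action is the category of sectors of a completely rational net.
\end{theorem}
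\pf
The net is rational by theorem \ref{th:muger} and proposition \ref{pr:flux},
and
\begin{equation}\label{eq:category}
\Rep\A_{K,k}\cong(\Sol_{F}(\B)^{F})^{0}_{R}
\end{equation}
We show in \S\ref{ss:choices} that this category is independent of all
choices.

(1) If $K$ is connected, we may take $F$ and $\E$ trivial, and then $M=Z$. If
$K$ is finite, $H$ and $M$ are trivial and $\A_{K,k}=\E^{K}$.

(2) By lemma \ref{le:flux}, the category \eqref{eq:category} is a gauging by
$F/N=\Pi$ of the local modules over $\bigoplus_{z\in Z}\alpha_{z}$ in
$\Rep\A_{n}$. By (1), these form $\C(K_{0},k)$. The action is induced by that of
$F$ on $\A_{n}$, which is conjugation by lemma \ref{le:action}. We take for
$\B_{0}$ the extension of $\A_{K,k}$ by $\Fun(\Pi)$. Equivalently, $\B_{0}$ is the
extension of $\B^{N}$ by $R$.

(3) Our data restrict to data for $K'$, with $F'=F\cap K'$ and the same $M$.
The resulting net is the extension of $\B^{F'}$ by $R$, which is
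$\B_{0}^{K'/K_{0}}$.

(4) Let $\E_{a}$ be a holomorphic net with a faithful action of $\Pi$ of class
$a$. For the new level we may use $\E\otimes\E_{a}$, multiplying $\alpha_{x}$ and
$v$ by the solitons and unitaries of $\E_{a}$. As $M$ maps trivially to $\Pi$,
this does not alter $R$. Hence $\B_{0}$ is replaced by $\B_{0}\otimes\E_{a}$ with
the diagonal action, and \eqref{eq:product} applies.

The last assertion is theorem \ref{th:gauging} applied to $\B_{0}$.
\halmos

\rem The net itself depends on $\E$, and its central charge exceeds the
Sugawara value by that of $\E$. Some auxiliary net is unavoidable, since the
Sugawara value is zero when $K$ is finite.

\subsection{Appendix: independence of choices}\label{ss:choices}

We examine the choices in turn.

\smallskip
{\it The holomorphic net.} The $\beta_{f}$ and $w$ identify $\Sol_{F}(\E)$ with
$\Vect_{F}^{\omega}$ as a tensor category. This identification determines the
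crossed structure, because the crossed braiding identifies the action of $f$
with conjugation by $\beta_{f}$. By \eqref{eq:product}, the pair
$(\Sol_{F}(\B),R)$ is thus independent of $\E$, $\beta$ and $w$ up to
equivalence.

\smallskip
{\it The paths and the cocycle.} Changing the $p_{h}$ changes the $\alpha_{x}$ by
inner automorphisms. Transporting $v$ accordingly gives an isomorphic algebra.
If $\omega$ is multiplied by the coboundary of a normalised Borel cochain $b'$,
we multiply $w$ by $b'|_{F}$ and $v$ by $\pi^{*}b'$. This leaves $\mu_{x,m}$ and
$\mu_{m,x}$ unchanged for $m\in M$, and therefore leaves $R$ unchanged.

\smallskip
{\it The integer $n$.} Let $n'$ be a multiple of $n$, and mark with a prime the
objects attached to it. If $x'\in\wt K'$ has image $x\in\wt K$, then
$\alpha_{x'}$ extends from $\B'$ to $\B$, where it equals
$\Ad u_{x'}\,\alpha_{x}$ for a unitary $u_{x'}$ representing a loop supported in
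$I$. Take $u$ Borel and equal to $1$ on $F$. Then
\begin{equation}
v'(x',y')=\alpha_{x'}(u_{y'})\,u_{x'}\,v(x,y)\,u_{x'y'}^{*}
\end{equation}
is a possible choice of $v$ for $n'$. For $z$ in $Z_{0}=\Ker(H_{n'}\to H_{n})$,
the $u_{z}$ are charged unitaries which generate $\B$ over $\B'$, implement the
$\alpha_{z}$, and satisfy $u_{z}u_{z'}=v'(z,z')u_{zz'}$. Thus $\B$ is the extension
of $\B'$ by the subalgebra $\bigoplus_{z\in Z_{0}}\alpha_{z}$ of $R'$. The $u_{m'}$,
$m'\in M'$, carry $\mu'$ and $e'$ to $\mu$ and $e$, and so identify $R'$, regarded as
an algebra over this subalgebra, with $R$. Forming local modules in stages, we
see that \eqref{eq:category} is the same for $n$ and $n'$. We may therefore
enlarge $n$ at will. By the observation following lemma \ref{le:action}, this
also disposes of the choice of the action of $K$.

\smallskip
{\it The cochain $b$.} Two choices differ by a Borel 2--cocycle on $\wt K$ which
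is trivial on $F$. Since $H^{3}(BH,\IZ)=0$, lemma \ref{le:cover} shows that it
becomes the coboundary of a function $a$ when $n$ is enlarged. Such a change
multiplies $e_{x,m}$ by $(a({}^{x}m)/a(m))^{\pm1}$ and $\mu_{m,m'}$ by
$(a(mm')/a(m)a(m'))^{\pm1}$. Rescaling the summands of $R$ undoes it.

\smallskip
{\it The group $F$.} If $F'\subseteq F$ are both admissible, data for $F$
restrict to data for $F'$, and $F'N=F$. The two categories are equivalent by
lemma \ref{le:flux}. Conjugation by $K_{0}$ preserves $k$, and therefore changes
$F$, $T$ and the chamber without changing the category. It remains to show that
two admissible subgroups $F_{1},F_{2}$ of $K_{1}$ lie, after conjugation by $T$,
in a third. Let $T[r]$ be the $r$--torsion subgroup of $T$, with $r$ so large that
it contains each $F_{i}\cap T$. The $F_{i}$ define two splittings of
$K_{1}/T[r]\to\Pi$, which differ by a class in $H^{1}(\Pi,T/T[r])$. Replacing $r$
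by $r|\Pi|$ multiplies this class by $|\Pi|$. The groups $F_{i}\,T[r|\Pi|]$ are
therefore conjugate under $T$, and the proof of theorem \ref{th:main} is complete.
\halmos

\section{Indefinite levels}\label{se:indefinite}

An even lattice $\Lambda$ of any signature defines a pointed modular category
$\C(\Lambda)$, whose simple objects form the quadratic group
$\Lambda^{*}/\Lambda$. The lattice can always be replaced by a positive definite
one with the same quadratic group \cite{Ni}. We show that this can no longer
be done in the presence of a finite group of symmetries. For earlier work on
orbifolds of pointed theories, see \cite{GR}.

\subsection{Categories of lattice type}

Say that a modular category is of lattice type if it is a gauging of
$\C(\Lambda)$, for some positive definite even $\Lambda$, by a finite group each
element of which acts on $\Lambda^{*}/\Lambda$ as an isometry of $\Lambda$ does.
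Examples are the categories $\C(K,k)$ with $K_{0}$ a torus and $k$ positive. So
are those of the orbifolds of a lattice net by finite groups normalising the
loop group of its torus.

\begin{lemma}\label{le:closed}
If $\D$ is of lattice type and $L\in\D$ is \'etale, then $\D^{0}_{L}$ is of
lattice type.
\end{lemma}
\pf
Write $\D=\X^{F}$. The largest subobject of $L$ lying in $\Rep F$ is a subalgebra
$\Fun(F/F')$. Passing to its local modules replaces $F$ by $F'$. We may
therefore assume that $L=\bigoplus_{f}L_{f}$ contains the unit of $\X$ once.

Then $L_{1}$ is the algebra of an $F$--stable isotropic subgroup of
$\Lambda^{*}/\Lambda$. It is a flux algebra with $\partial$ trivial. By lemma
\ref{le:flux}, passing to its local modules replaces $\Lambda$ by an even
overlattice, which the given isometries preserve. So we may assume that
$L_{1}=1$.

Being connected and separable in $\X$, the algebra $L$ is simple as a right
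module over itself. Hence $L_{f}\otimes L\to L$ is onto whenever $L_{f}\neq0$. The
support of $L$ is thus a subgroup by which $L$ is strongly graded. As $L_{1}=1$,
the non--zero $L_{f}$ are invertible. So $L$ is a flux algebra, and lemma
\ref{le:flux} applies again.
\halmos

\subsection{An obstruction from reciprocity}

Let $\ell=233$, a prime congruent to $-1$ modulo $39$. Give $Q=\IF_{\ell^{2}}$ the
quadratic form $q(x)=e^{2\pi i\,x^{\ell+1}/\ell}$, which is trivial only at $x=0$.
The group $\IZ_{39}$ of $39$th roots of unity in $\IF_{\ell^{2}}$ acts on $(Q,q)$ by
multiplication. Conditions of the following kind are familiar for isometries of
unimodular lattices, see \cite{GM}.

\begin{proposition}\label{pr:reciprocity}
There is no positive definite even lattice $\Lambda$ with
$\Lambda^{*}/\Lambda\cong Q$ and an isometry which acts on $Q$ as a generator of
$\IZ_{39}$.
\end{proposition}
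\pf
Suppose that $g$ is such an isometry. It has finite order and, replacing it by a
power, we may assume that this order involves only the primes $3$ and $13$. Then
$\Lambda[\frac1{39}]$ is the orthogonal sum of the kernels of the cyclotomic
polynomials in $g$. Since $\Phi_{39}(g)$ annihilates $Q$, the kernel $P$ of
$\Phi_{39}(g)$ satisfies $P^{*}/P\cong Q$.

Let $E=\IQ(\zeta)$, with $\zeta$ a primitive $39$th root of unity. Let $E^{+}$ be
its real subfield and $\mathcal O=\IZ[\frac1{39},\zeta]$. Then $P$ is a projective
$\mathcal O$--module, and its inner product is $\Tr_{E/\IQ}h$ for a totally
positive definite hermitian form $h$. The different of $E$ is invertible in
$\mathcal O$, so $P^{*}$ is also the dual of $P$ for $h$. Moreover
$Q\cong\mathcal O/\mathfrak l$ for a prime $\mathfrak l$ above $\ell$. It is inert
over $E^{+}$ because $\ell\equiv-1$ modulo $39$. Write
$P=\bigoplus\mathfrak a_{i}e_{i}$, and set $\mathfrak a=\prod\mathfrak a_{i}$ and
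$d=\det h(e_{i},e_{j})$. Computing the index of $P$ in $P^{*}$ gives
\begin{equation}\label{eq:index}
d\,\mathfrak a\,\overline{\mathfrak a}=\mathfrak l
\end{equation}

Since $39$ is not a prime power, $E/E^{+}$ is unramified at all finite places. As
$d\in E^{+}$ is totally positive, Artin reciprocity implies that the sum of its
valuations at the inert primes is even. The primes above $3$ and $13$ split,
because $-1$ is neither a power of $3$ modulo $13$ nor a power of $13$ modulo $3$.
By \eqref{eq:index}, the valuation of $d$ is odd at $\mathfrak l$ and even at every
other inert prime. This is a contradiction.
\halmos

The action of $\IZ_{39}$ on the pointed category of $(Q,q)$ comes from an
extension $\X$, since $H^{3}(\IZ_{39},Q)$ and $H^{4}(\IZ_{39},\IC^{*})$ are zero. The
gauging $\D=\X^{\IZ_{39}}$ is unitary \cite{CGPW}, of dimension $(39\cdot233)^{2}$.

\begin{theorem}\label{th:obstruction}
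$\D$ is an integral modular category which is not of lattice type. In
particular, it is not equivalent to $\C(K,k)$ with $K_{0}$ a torus and $k$
positive. Nor is it the category of any finite index local extension of an
orbifold of a lattice net by a finite group normalising the loop group of its
torus.
\end{theorem}
\pf
Let $X\in\X_{g}$ be simple, with $g\neq1$, and let $x\in Q$. The crossed braiding
gives $x\otimes X\cong X\otimes x\cong g(x)\otimes X$. Since $g-1$ is invertible on
$Q$, all of $Q$ stabilises $X$. Thus $X\otimes X^{*}=\bigoplus_{x\in Q}x$ and
$\dim X=\ell$, so that $\D$ is integral.

We claim that any Tannakian subcategory of $\D$ lies in $\Rep\IZ_{39}$. A simple
object of degree one which is not in $\Rep\IZ_{39}$ is supported on a non--zero
orbit in $Q$, and has twist $q(x)\neq1$. If $Y$ is simple of degree $g\neq1$, then
$Y\otimes Y^{*}$ contains such an object. This proves the claim.

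Suppose now that $\D$ is a gauging of $\C(\Lambda)$ by $F$. By the claim,
$F=\IZ_{39}/S$ for a subgroup $S$, and $\C(\Lambda)\cong(\X_{S})^{S}$. The latter is
pointed only if $S$ is trivial. Hence $\Lambda^{*}/\Lambda\cong Q$, with $F$ acting as
$\IZ_{39}$, and $\D$ is not of lattice type by proposition \ref{pr:reciprocity}. The
remaining assertions follow from theorem \ref{th:main} and lemma \ref{le:closed}.
\halmos

\rem The category $\D$ does come from an indefinite lattice. The field $E^{+}$ has
class number one \cite{Was}. Let $\delta$ generate its different, and let
$d\in E^{+}$ generate $\mathfrak l$. The form $\Tr_{E/\IQ}(dx\overline y/\delta)$ makes
$\IZ[\zeta]$ an even lattice of rank $24$, with dual $d^{-1}\IZ[\zeta]$. Its
discriminant form is a $\zeta$--invariant form on $\IF_{\ell^{2}}$, and is therefore
equivariantly isomorphic to $q$. In physical terms, $\D$ describes a Chern--Simons
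theory with gauge group $\T^{24}\rtimes\IZ_{39}$ at an indefinite level.

\end{document}
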